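# Gaussian multiplicative chaos without a first moment

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Shamov's definition, a multiplicative chaos of the planar Gaussian free field $X$ is a random measure, determined by $X$, that is multiplied by $e^{\gamma h}$ when a smooth function $h$ is added to $X$. We find all such measures, with no assumption on their expectation. A chaos with the same null sets as a given measure $\nu$ exists if and only if $\nu$ charges no set of Hausdorff dimension less than $\gamma^2/2$, and it is then unique up to a deterministic density. The critical case is included: every measure of exact dimension $\alpha>0$ carries a chaos at $\gamma=\sqrt{2\alpha}$. Earlier constructions at criticality need a regularity condition on $\nu$, without which they can degenerate. We also obtain the critical chaos as a limit of suitably normalized subcritical ones.

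## 1. Introduction

Let $X$ be the Gaussian free field with zero boundary values on a bounded domain $D\subset\mathbb C$, with covariance $G(x,y)=-\log|x-y|+O(1)$, and let $\gamma>0$. Whatever meaning is given to $e^{\gamma X}\nu(dx)$, it should respond in the obvious way to a smooth change of the field. Following Shamov [24], call a measurable map $X\mapsto M=M^X$, with values in the Radon measures on $D$, a *$\gamma$-chaos* if

$$M^{X+h}=e^{\gamma h}M^X\quad\text{a.s., for every }h\in C_c^\infty(D).\tag{1.1}$$

Say that $M$ is *based on* $\nu$ if, for Borel sets $A$, we have $M(A)=0$ a.s. exactly when $\nu(A)=0$. Every chaos is based on some finite measure. Multiplying $M$ by a deterministic density preserves (1.1), so only the null sets of $\nu$ matter. We ask which measures $\nu$ carry a $\gamma$-chaos, and whether that chaos is unique up to a density.

Both questions are well understood in the subcritical case. If $\nu$ has dimension greater than $\gamma^2/2$, Kahane's construction [18, 5] gives a chaos with mean $\nu$, and Shamov [24] proved that a $\sigma$-finite mean determines the chaos. When the dimension equals $\gamma^2/2$, the mean can be infinite on every set that is not null, and this theory no longer applies. A critical chaos has been constructed for Lebesgue measure [11, 12] and for measures that pass an integral test [20]. For other measures it was not known whether one exists. The solutions of (1.1) with infinite mean are left aside in [24], and to our knowledge their uniqueness has remained open.

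We answer both questions completely. The following special case shows the form of the answer.

**Theorem 1.1.** *Let $\nu\neq0$ be a finite measure on $D$ such that $\log\nu(B(x,r))/\log r\to\alpha$ as $r\downarrow0$ for $\nu$-a.e. $x$. There is a $\gamma$-chaos based on $\nu$ if and only if $\gamma\le\sqrt{2\alpha}$. Any two such chaoses differ by a deterministic density.*

No rate of convergence is assumed. In particular, the theorem applies to the Cantor measures of dimension one in [20, Section 2.5], placed on a segment in $D$. These were constructed to show that the standard critical approximations can all tend to zero.

A chaos is usually studied by weighting the law of $X$ with $M(dx)$, which requires a mean. We weight it instead with $M(dx)e^{-M(D)}$, which always has finite total mass. The weighted field is not Gaussian, but it is positively correlated and obeys an integration by parts formula. Together these facts show that a neighbourhood of the marked point $x$ influences the rest of the field only in proportion to the mass it contains. Since a chaos has no atoms, uniqueness follows. A similar bound prevents subcritical chaoses from concentrating as their parameter increases to $\gamma$, and this gives existence.

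## 2. Main results

Throughout, $\nu$ is a Radon measure on $D$. The condition that decides existence is:

**(A1)** $\nu(A)=0$ for every Borel set $A$ with $\dim_H A<\gamma^2/2$.

By [14, Chapter 10], (A1) is equivalent to

$$\liminf_{r\downarrow0}\frac{\log\nu(B(x,r))}{\log r}\ge\frac{\gamma^2}{2}\quad\text{for }\nu\text{-a.e. }x.\tag{2.1}$$

**Theorem 2.1.** *A $\gamma$-chaos based on $\nu$ exists if and only if* (A1) *holds.*

**Theorem 2.2.** *For any two $\gamma$-chaoses $M_1,M_2$ there is a deterministic Borel function $g:D\to[0,1]$ such that $M_1=g\,(M_1+M_2)$ a.s. In particular, if both are based on $\nu$, then $M_2=g'M_1$ a.s. for a deterministic $g':D\to(0,\infty)$.*

Theorem 1.1 follows from these two results and (2.1). To fix the density we need a substitute for the normalization $\mathbb EM=\nu$. For this we add a second assumption.

**(A2)** $\nu$ has compact support $K\subset D$, and $\nu(D)<1$.

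Call a finite random measure $M$ *balanced* if

$$\mathbb E\,\frac{M(dx)}{1+M(D)}=\nu(dx).\tag{2.2}$$

A balanced chaos is based on $\nu$.

**Theorem 2.3.** *Assume* (A1) *and* (A2). *For each $\beta\in(0,\gamma]$ there is exactly one balanced $\beta$-chaos $M_\beta$. For $\beta<\gamma$ it is a deterministic density times the classical chaos with mean $\nu$. As $\beta\uparrow\gamma$, $M_\beta\to M_\gamma$ weakly in probability.*

**Corollary 2.4.** *Formula* (2.2) *defines a bijection from the $\gamma$-chaoses carried by a deterministic compact subset of $D$ onto the measures satisfying* (A1) *and* (A2).

## 3. Further results and discussion

We need the following fact at an early stage. It explains why the atomic measures of the supercritical phase do not appear above.

**Proposition 3.1.** *Every $\gamma$-chaos is a.s. atomless.*

The critical Liouville measure $M'$ of [11, 12] is a $2$-chaos based on Lebesgue measure; see also [20, Section 2.3] and [23]. Theorems 2.1 and 2.2 therefore have the following consequence.

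**Corollary 3.2.** *Let $M$ be a $2$-chaos with $M(A)=0$ a.s. for every Lebesgue null set $A$. Then $M=gM'$ for a deterministic $g$. For $\gamma>2$, the only $\gamma$-chaos is zero.*

We now compare these results with earlier work. The closest existence theorem is Lacoin's [20]. For log-correlated fields on $\mathbb R^d$ and $\gamma=\sqrt{2d}$, he proves convergence of the derivative martingale and of the Seneta–Heyde approximations when, locally,

$$\iint|x-y|^{-d}e^{-\rho(\log(1/|x-y|))}\,\nu(dx)\nu(dy)<\infty$$

for an increasing $\rho$ with $\int_1^\infty\rho(u)u^{-3/2}du<\infty$. He also shows that this condition is close to optimal for those approximations. For the free field, Theorem 2.1 shows that such a condition is not needed for the existence of the chaos itself.

Earlier uniqueness theorems at criticality are of two kinds. Junnila and Saksman [17] show that different approximations have the same limit. Biskup and Louidor [9] characterize the law of $M'$ by a list of properties that includes covariance and an asymptotic condition on the Laplace transform. Theorem 2.2 assumes only (1.1). For Lebesgue measure, the critical chaos was obtained from subcritical ones in [4], with an explicit normalization. The nonexistence of a supercritical area measure was proved in [7] for measures obeying a coordinate change rule, which we do not impose.

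On a tree, the counterpart of (1.1) is the recursion behind the smoothing transform, and measurability with respect to the field is called endogeny [2]. For identically distributed weights, uniqueness of fixed points without a first moment is proved in [13, 8, 3], and endogeny in [3, Theorem 6.2]. Those proofs condition Laplace functionals on an initial part of the tree. Conditioning on a grid has a similar role in Section 9. They also use renewal theory, which is not available for a general $\nu$.

Section 4 collects Gaussian preliminaries. Proposition 3.1 and the necessity of (A1) are proved in Section 5. Section 6 contains the correlation inequality, from which Theorem 2.2 is derived in Section 7. Sections 8 and 9 construct the subcritical approximations and their limit, and Section 10 completes the proofs. Section 11 comments on other fields.

## 4. Shifts and locality

Let $H=H_0^1(D)$, with inner product $(f,h)_\nabla=(2\pi)^{-1}\int\nabla f\cdot\nabla h$, and let $H_c=H\cap C(D)$. Let $\mathcal P$ be the set of finite positive measures $\sigma$, compactly supported in $D$, whose potential $G\sigma$ belongs to $H_c$. For these, $X(\sigma)=(X,G\sigma)_\nabla$. We regard nonnegative test functions as elements of $\mathcal P$, and we write $M(V)=\int V\,dM$. Standard facts on the free field can be found in [6].

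The Cameron–Martin formula and its derivative are

$$\mathbb E\,\Phi(X+h)=\mathbb E\big[\Phi(X)e^{(X,h)_\nabla-\|h\|_\nabla^2/2}\big],\qquad \mathbb E\big[\Phi\cdot(X,h)_\nabla\big]=\mathbb E\,\partial_h\Phi .\tag{4.1}$$

Whenever we use the second formula, $\Phi$ is a product of bounded smooth, Gaussian and lognormal factors with a polynomial in some masses, damped by the exponential of minus a dominating mass. Differentiation under the expectation is then justified by dominated convergence.

Let $U$ be a finite union of disjoint open discs or squares, with $\overline U\subset D$. The Markov property gives $X=Y_U+\sum_SX^S$, where $S$ runs over the components of $U$. The summands are independent, $X^S$ is a free field in $S$, and $Y_U$ is harmonic in $U$. For $y\in S$ we have $Y_U(y)=X(\omega_y)$, where $\omega_y\in\mathcal P$ is harmonic measure on $\partial S$. Moreover $G\omega_y=G(y,\cdot)$ outside $S$.

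**Lemma 4.1.** *Let $M$ be a $\gamma$-chaos.*

(a) *Equation* (1.1) *holds for every $h\in H_c$.*

(b) *Let $H_1\subset H$ be a closed subspace. If $\Phi(X+h)=\Phi(X)$ a.s. for all $h$ in a dense subspace of $H_1$, then $\Phi$ is a.s. a function of $\{(X,h)_\nabla:h\perp H_1\}$. In particular, events invariant under all smooth shifts are trivial.*

(c) *The restriction $M|_{D\setminus U}$ is a function of $Y_U$. For each component $S$ we have $M|_S=e^{\gamma Y_U}M^S$, where $M^S$ is a function of $X^S$.*

*Proof.* (a) Using a cutoff and mollification, choose test functions $h_n\to h$ in $H$ and uniformly on a given compact set. For any measurable $\Phi$, we have $\Phi(X+h_n)\to\Phi(X+h)$ in probability. This is clear for continuous cylinder functions, and it extends because the Cameron–Martin densities are bounded in $L^2$. Now pass to the limit in (1.1).

(b) We may assume that $\Phi$ is bounded. Let $\Psi$ be a bounded function of the stated variables. By (4.1), $\mathbb E[\Phi\Psi e^{(X,h)_\nabla-\|h\|^2_\nabla/2}]=\mathbb E[\Phi\Psi]$ for $h\in H_1$. The products of such $\Psi$ with such exponentials are total in $L^2$, so $\Phi$ equals its conditional expectation.

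(c) The first measure is invariant under shifts in $C_c^\infty(U)$. The measure $e^{-\gamma Y_U}M|_S$ is invariant under shifts in $C_c^\infty(U\setminus S)$. By (a), it is also invariant under the projections of test functions onto $H_0^1(U)^\perp$, which are continuous. Apply (b). ∎

## 5. The simple implications

The restriction of a chaos to a deterministic Borel set is again a chaos. In this section we may therefore assume that $M$ is carried by a compact set $K\subset D$, so that $Z=M(D)$ is finite. For a Borel set $A$ and $h\in H_c$,

$$\partial_h\big(M(A)e^{-Z}\big)=\gamma e^{-Z}\big(M(h\mathbf 1_A)-M(A)M(h)\big).\tag{5.1}$$

*Proof of Proposition 3.1.* Partition $K$ into sets $A_j$ by a grid of small mesh $r$. Choose test functions $0\le h_j\le1$, equal to $1$ on $A_j$, with support of diameter $O(r)$ and $\|h_j\|_\nabla\le C$. Put

$$w_j=M(A_j)e^{-Z},\qquad \xi_j=(X,h_j)_\nabla-\gamma+\gamma M(h_j).$$

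By (4.1) and (5.1), $\mathbb E[w_j\xi_j\Phi]=\mathbb E[w_j\,\partial_{h_j}\Phi]$. Taking $\Phi=\xi_j$ gives

$$\sum_j\mathbb E[w_j\xi_j^2]\le\mathbb E\big[Ze^{-Z}(C^2+\gamma^2Z)\big]\le C_1 .$$

Next take $\Phi=e^{-Z}-F$, where $F$ is a $C_b^1$ function of finitely many variables $X(f)$, $f\in C_c^\infty(D)$. Then $\partial_{h_j}\Phi=-\gamma M(h_j)e^{-Z}+O(r^2)$, uniformly in $j$. Since $\sum_jw_j\le1$, the Cauchy–Schwarz inequality yields

$$\gamma\,\mathbb E\Big[e^{-2Z}\sum_xM(\{x\})^2\Big]\le\gamma\,\mathbb E\Big[e^{-2Z}\sum_jM(A_j)M(h_j)\Big]\le C_1^{1/2}\|e^{-Z}-F\|_2+O(r^2).$$

Let $r\to0$. As $Z$ is a function of $X$, the remaining norm can be made arbitrarily small. ∎

**Proposition 5.1.** *If $M$ is a $\gamma$-chaos and $A$ is a Borel set with $\dim_HA<\gamma^2/2$, then $M(A)=0$ a.s.*

*Proof.* We may assume that $A\subset K$ and that $M$ is carried by $A$. Choose $a\in(0,\gamma)$ with $\dim_HA<a^2/2$. Given a small $\delta>0$, cover $A$ by discs $B(z_i,r_i)$ with $z_i\in A$, $r_i\le\delta$ and $\sum_ir_i^{a^2/2}\le\delta$. Partition $A$ into Borel sets $A_i\subset B(z_i,r_i)$.

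Let $\sigma_i$ be the uniform probability on $\partial B(z_i,r_i)$, and put $h_i=G\sigma_i$ and $\ell_i=\log(1/r_i)$. Uniformly in $y\in K$,

$$h_i(y)=-\log\max(r_i,|y-z_i|)+O(1),\qquad\operatorname{Var}X(\sigma_i)=\ell_i+O(1).$$

By (4.1) and (5.1),

$$\sum_i\mathbb E\Big[M(A_i)e^{-Z}\frac{X(\sigma_i)}{\ell_i}\Big]=\gamma\,\mathbb E\Big[e^{-Z}\sum_i\frac{M(h_i\mathbf 1_{A_i})-M(A_i)M(h_i)}{\ell_i}\Big].$$

Let $i(x)$ be the index of the set containing $x$. The function $h_{i(x)}(y)/\ell_{i(x)}$ is bounded. As $\delta\to0$, it tends to $1$ for $y=x$ and to $0$ for $y\ne x$. Since $M$ has no atoms, the right side tends to $\gamma\,\mathbb E[Ze^{-Z}]$. The left side is at most

$$a\,\mathbb E[Ze^{-Z}]+\sum_i\mathbb E\big(X(\sigma_i)/\ell_i-a\big)_+\le a\,\mathbb E[Ze^{-Z}]+C\delta .$$

Since $a<\gamma$, we get $Z=0$ a.s. ∎

## 6. A correlation inequality

Fix a $\gamma$-chaos $M$. Call a random variable *increasing* if it is a limit in probability of variables

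$$\Phi\big(X(\sigma_1),\dots,X(\sigma_m),M(W_1),\dots,M(W_l)\big).\tag{6.1}$$

Here $\Phi$ is bounded, continuous and nondecreasing in each argument, $\sigma_i\in\mathcal P$, and the $W_j\ge0$ are bounded Borel functions of compact support. For $\sigma\in\mathcal P$ and a function $V$ of the same kind as the $W_j$, define a probability measure by

$$d\mathbb P_{\sigma,V}\propto e^{X(\sigma)-M(V)}\,d\mathbb P .$$

For $f\in\mathcal P$ and $h=Gf$, formula (4.1) gives

$$\mathbb E_{\sigma,V}X(f)=\sigma(h)-\gamma\,\mathbb E_{\sigma,V}M(Vh).\tag{6.2}$$

**Proposition 6.1.** *Increasing variables in $L^2(\mathbb P_{\sigma,V})$ have nonnegative covariance under $\mathbb P_{\sigma,V}$.*

For the usual interactions, inequalities of this kind are proved by lattice approximation [16, 1]. Here $M$ is not given by any approximation, so we construct one from (1.1).

*Proof.* With $u=G\sigma$, the law of $X$ under $\mathbb P_{\sigma,V}$ is that of $X+u$ under $\mathbb P_{0,Ve^{\gamma u}}$. This shift preserves the class (6.1), so we may take $\sigma=0$. By truncation, it suffices to treat two variables $F_1,F_2$ of the form (6.1). Let the compact set $K$ contain the supports of $V$ and of all the $W_j$.

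*Thinning the measure.* Tile the plane by half-open squares of small side $\delta$, and mark them independently with probability $\eta$. Keep a marked square if it meets $K$ and none of its eight neighbours is marked. Let $S_1,\dots,S_n$ be the kept squares and $S$ their union. Put $p=\eta(1-\eta)^8$ and $M_S=p^{-1}\mathbf 1_SM$.

Given $X$, and for $W$ equal to $V$ or to one of the $W_j$, the variable $M_S(W)$ has mean $M(W)$ and variance at most

$$p^{-1}\|W\|_\infty^2\,(M\otimes M)\{(x,y)\in K^2:|x-y|\le5\delta\}.$$

By Proposition 3.1 this tends to $0$ with $\delta$. Also, the expected area of $S$ is $O(\eta)$. Letting $\eta\to0$ and $\delta\to0$ sufficiently fast, we find a deterministic sequence of configurations $S$ along which $|S|\to0$ and $M_S(W)\to M(W)$ in probability for these $W$.

*The inequality for a fixed configuration.* Let $H_S$ be the closure in $H$ of the test functions that are constant near each $\overline{S_i}$. Then

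$$H_S=\operatorname{span}(e_1,\dots,e_n)\oplus H_0^1(D\setminus\overline S),$$

where $e_i\ge0$ equals $1$ on $S_i$, vanishes on the other squares, and is harmonic in $D\setminus\overline S$. For $i\ne j$, the function $e_i+e_j$ has least energy among the functions with its values on the squares. Since $|e_i-e_j|$ is such a function, $(e_i,e_j)_\nabla\le0$.

Decompose $X$ accordingly into independent parts,

$$X=\sum_i\phi_ie_i+X^0+X^\perp .$$

The Gaussian vector $\phi$ has inverse covariance matrix $((e_i,e_j)_\nabla)$, and $X^0$ is a free field in $D\setminus\overline S$. By Lemma 4.1(b), the measure $e^{-\gamma\phi_i}M|_{S_i}$ is a function of $X^\perp$.

Condition on $X^\perp$ and weight by $w=e^{-M_S(V)}$. Then $\phi$ has density proportional to

$$\exp\Big(-\tfrac12\sum_{i,j}(e_i,e_j)_\nabla\phi_i\phi_j-\sum_ic_ie^{\gamma\phi_i}\Big),\qquad c_i\ge0 .$$

The mixed second derivatives of the exponent are nonnegative, so $\phi$ is associated by the FKG inequality [19]. The variables $X^0(\sigma_i)$ are independent of $\phi$ and are Gaussian with nonnegative covariances, so they are associated by Pitt's theorem [22]. The two families are therefore jointly associated.

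Let $\tilde F_k$ be $F_k$ with $M$ replaced by $M_S$. It is nondecreasing in both families. Hence

$$\mathbb E[\tilde F_1\tilde F_2w\mid X^\perp]\;\mathbb E[w\mid X^\perp]\ge\mathbb E[\tilde F_1w\mid X^\perp]\;\mathbb E[\tilde F_2w\mid X^\perp].\tag{6.3}$$

*Passing to the limit.* The kept squares are at distance at least $\delta$ from one another. Using cutoffs with gradient $O(1/\delta)$, a test function $h$ can be made constant near each of them at the cost of a change with squared norm at most $C_h|S|$. So the projections onto $H_S$ converge strongly to the identity.

It follows that $\mathbb E[\Psi\mid X^\perp]\to\mathbb E\Psi$ in $L^1$ for every integrable $\Psi$. Indeed, this is explicit for $\Psi=e^{(X,h)_\nabla}$, and these variables are total. Finally, $\tilde F_k\to F_k$ and $w\to e^{-M(V)}$ boundedly in probability. The limit of (6.3) is the assertion. ∎

## 7. Proof of Theorem 2.2

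Let $M$ be a $\gamma$-chaos carried by a compact set $K$, and put $Z=M(D)$. For a $\gamma$-chaos $N\le M$, define

$$m_N(dx)=\mathbb E\big[N(dx)e^{-Z}\big].$$

We show that $M$ and $m_N$ determine $N$. For a disc $B$ with $\overline B\subset D$ and a point $x\in B$, write $Y=Y_B$ and let

$$d\mathbb P^{B,x}\propto e^{\gamma Y(x)-M(D\setminus B)}\,d\mathbb P .$$

This is the measure $\mathbb P_{\gamma\omega_x,\mathbf 1_{K\setminus B}}$ of Section 6, and it does not depend on $N$.

Fix nonnegative test functions $f_1,\dots,f_m$ and a bounded, nondecreasing, Lipschitz function $\Phi\ge0$. Put

$$F=\Phi(X(f_1),\dots,X(f_m)),\qquad F_B=\Phi(Y(f_1),\dots,Y(f_m)).$$

**Proposition 7.1.** *There is a constant $C$, depending only on $\gamma$, $\Phi$ and the $f_i$, such that for every Borel set $A\subset B$,*

$$0\le\int_A\mathbb E^{B,x}[F_B]\,m_N(dx)-\mathbb E\big[F_BN(A)e^{-Z}\big]\le C\,\mathbb E\big[N(A)M(B)e^{-Z}\big].$$

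*Proof.* By Lemma 4.1(c), on $B$ we have $M=e^{\gamma Y}M^B$ and $N=e^{\gamma Y}N^B$, with $(M^B,N^B)$ independent of $Y$. Also, $M|_{D\setminus B}$ is a function of $Y$.

Fix $x\in B$ and a value $\lambda$ of $M^B$. For almost every $\lambda$, the variable $R=\exp(-\int_Be^{\gamma Y}d\lambda)$ is a.s. positive. Let $c(x,\lambda)=\mathbb E[e^{\gamma Y(x)-M(D\setminus B)}R]$, and let $\mathbb Q=\mathbb Q^{x,\lambda}$ be the law of $Y$ whose density with respect to $\mathbb P^{B,x}$ is proportional to $R$. By independence, for $\Psi=\Psi(Y,M^B)\ge0$,

$$\mathbb E\big[\Psi\,N(A)e^{-Z}\big]=\mathbb E\int_Ac(x,M^B)\,\mathbb Q^{x,M^B}\big[\Psi(\cdot,M^B)\big]\,N^B(dx).\tag{7.1}$$

The variable $-R$ is increasing. To see this, restrict the integral to compact subsets of $B$ and approximate it by Riemann sums in the variables $Y(y)=X(\omega_y)$. Proposition 6.1 therefore gives

$$\mathbb Q[\Psi]\le\mathbb E^{B,x}[\Psi]\tag{7.2}$$

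for increasing, square-integrable functions $\Psi$ of $Y$.

We have $Y(f_i)=X(f_i^B)$, where $f_i^B\in\mathcal P$ is obtained by sweeping the part of $f_i$ in $B$ onto $\partial B$. Its potential $h_i=Gf_i^B$ is harmonic in $B$ and satisfies $0\le h_i\le Gf_i$. Integration by parts in $Y$ along $h_i$ gives

$$\mathbb E^{B,x}[Y(f_i)]=\gamma h_i(x)-\gamma\,\mathbb E^{B,x}\big[M(h_i\mathbf 1_{D\setminus B})\big],$$

$$\mathbb Q[Y(f_i)]=\gamma h_i(x)-\gamma\,\mathbb Q\big[M(h_i\mathbf 1_{D\setminus B})\big]-\gamma\,\mathbb Q\Big[\int_Bh_ie^{\gamma Y}d\lambda\Big].$$

Subtract, and apply (7.2) to $M(h_i\mathbf 1_{D\setminus B})$. This gives

$$\mathbb E^{B,x}[Y(f_i)]-\mathbb Q[Y(f_i)]\le\gamma\|Gf_i\|_\infty\,\mathbb Q\Big[\int_Be^{\gamma Y}d\lambda\Big].$$

If $L$ is the Lipschitz constant of $\Phi$, then both $F_B$ and $L\sum_iY(f_i)-F_B$ are increasing. Two more applications of (7.2) give

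$$0\le\mathbb E^{B,x}[F_B]-\mathbb Q[F_B]\le C\,\mathbb Q\Big[\int_Be^{\gamma Y}d\lambda\Big].$$

Integrate this as in (7.1), noting that $\mathbb E[c(x,M^B)N^B(dx)]=m_N(dx)$ on $B$. ∎

The last step, from stochastic order and nearly equal means to nearly equal laws, is a classical device for ferromagnets [21].

*Proof of Theorem 2.2.* Partitioning $D$ into relatively compact Borel sets, we may assume that $M=M_1+M_2$ is carried by a compact set $K$. Write $m_{M_1}=g\,m_M$ with $0\le g\le1$. The chaoses $N_1=M_1$ and $N_2=gM$ are both at most $M$, and $m_{N_1}=m_{N_2}$.

Let $A\subset K$ be Borel. For small $r$, partition $A$ into $O(r^{-2})$ sets $A_j$, each contained in a disc $B_j$ of radius $r$. Apply Proposition 7.1 to $N_1$ and $N_2$ and subtract. We obtain

$$\Big|\sum_j\mathbb E\big[F_{B_j}\,(N_1-N_2)(A_j)\,e^{-Z}\big]\Big|\le C\,\mathbb E\big[e^{-Z}(M\otimes M)\{|x-y|\le2r\}\big].$$

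The right side tends to $0$ with $r$, by Proposition 3.1. The variable $X(f_i)-Y_{B_j}(f_i)=X^{B_j}(f_i)$ has variance $O(r^4)$, so $\mathbb E\max_j|F-F_{B_j}|=O(r)$. Hence

$$\mathbb E\big[F\,N_1(A)e^{-Z}\big]=\mathbb E\big[F\,N_2(A)e^{-Z}\big].$$

The variables $F$ form a multiplicative class that generates $\sigma(X)$. Thus $N_1(A)=N_2(A)$ a.s. for each $A$, and so $M_1=gM$ a.s.

If $M_1$ and $M_2$ are both based on $\nu$, then $0<g<1$ $\nu$-a.e., and we take $g'=(1-g)/g$. ∎

## 8. Balanced subcritical chaos

In this section and the next, (A1) and (A2) are in force. For $b<\gamma$ and $l\ge1$, put

$$K_{b,l}=\{x\in K:\nu(B(x,r))\le l\,r^{b^2/2}\text{ for all }r>0\}.$$

By (2.1), $\nu(K\setminus K_{b,l})\to0$ as $l\to\infty$.

Fix $0<\beta<\gamma$. We use the following result [5, Theorem 1.1]. If a compactly supported measure $\mu$ satisfies $\iint|x-y|^{-s}\mu(dx)\mu(dy)<\infty$ for some $s>\beta^2/2$, then the measures $e^{\beta X_\varepsilon-\beta^2\mathbb EX_\varepsilon^2/2}\mu$, built from mollifications of $X$, converge in probability to a measure with mean $\mu$. The limit clearly satisfies (1.1) with parameter $\beta$.

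This applies to the restriction of $\nu$ to $K_{b,l}$ when $b>\beta$. Letting $l\to\infty$ gives a $\beta$-chaos $\tilde M$ with mean $\nu$, which we call the classical chaos.

For a $\beta$-chaos $M$, a point $x\in K$ and $a\ge0$, write

$$M_{x,a}(dy)=e^{\beta aG(x,y)}M(dy).$$

The next lemma is the standard rooted measure formula (compare [24, Theorem 4]).

**Lemma 8.1.** *For measurable $\Psi\ge0$,*

$$\mathbb E\int\Psi(x,\tilde M)\,\tilde M(dx)=\int\mathbb E\,\Psi(x,\tilde M_{x,\beta})\,\nu(dx).$$

*Proof.* Let $A$ be contained in a disc $B$, and let $V\ge0$ be bounded and vanish on $B$. By Lemma 4.1(c),

$$\mathbb E\big[\tilde M(A)e^{-\tilde M(V)}\big]=\int_A\mathbb E\big[e^{\beta Y_B(x)-\tilde M(V)}\big]\,\mathbb E\tilde M^B(dx).$$

The case $V=0$ identifies $\mathbb E\tilde M^B$. By (4.1), the right side then equals $\int_A\mathbb E\,e^{-\tilde M_{x,\beta}(V)}\nu(dx)$.

For general $A$ and $V$, cut $A$ into small pieces, set $V$ to zero on a small disc around each piece, and let the mesh tend to zero. As $\tilde M$ has no atoms, the same identity results. Taking $V$ to be a small constant shows that $\tilde M_{x,\beta}$ is a.s. finite for $\nu$-a.e. $x$. Laplace functionals then determine both sides. ∎

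**Lemma 8.2.** *There is a Borel function $g\ge1$ such that $M_\beta=g\tilde M$ is finite and balanced. For $\nu$-a.e. $x$,*

$$g(x)\,\mathbb E\big[(1+(M_\beta)_{x,\beta}(D))^{-1}\big]=1.\tag{8.1}$$

*Proof.* We use a monotone iteration of the kind introduced by Fortet [15] for the Schrödinger system. Define

$$\mathcal Tg(x)=1\big/\mathbb E\big[(1+\tilde M_{x,\beta}(g))^{-1}\big].$$

The map $\mathcal T$ is order preserving. Put $g_0=1$ and $g_{j+1}=\min(\mathcal Tg_j,j+2)$. Then $g_j$ increases to a function $g$ with values in $[1,\infty]$, and $g=\mathcal Tg$. Since $g_j\le\mathcal Tg_j$, Lemma 8.1 gives

$$\mathbb E\,\frac{\tilde M(g_j)}{1+\tilde M(g_j)}=\int\frac{g_j}{\mathcal Tg_j}\,d\nu\le\nu(D)<1 .$$

So $\tilde M(g)<\infty$ with positive probability, and hence a.s. by Lemma 4.1(b). By Lemma 8.1, $\tilde M_{x,\beta}(g)<\infty$ a.s. for $\nu$-a.e. $x$. Thus $g=\mathcal Tg$ is finite $\nu$-a.e. This is (8.1), and (2.2) follows from Lemma 8.1. ∎

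**Lemma 8.3.** *For each value of the parameter there is at most one balanced chaos.*

*Proof.* Let $M$ and $\hat M$ be balanced. By Theorem 2.2, $\hat M=gM$ with $0<g<\infty$. Adjoin a point $\partial$ to $K$, set $g(\partial)=1$, and put $J=(1+\hat M(D))/(1+M(D))$. Consider

$$Q(dX,dx)=\mathbb P(dX)\,\frac{(M+\delta_\partial)(dx)}{1+M(D)},\qquad \hat Q=\frac{g(x)}{J(X)}\,Q .$$

By (2.2), both have marginals $\mathbb P$ and $\nu+(1-\nu(D))\delta_\partial$. With $\chi(s)=s/(1+s)$, it follows that

$$\int\big(g/J-1\big)\big(\chi(g)-\chi(J)\big)\,dQ=0 .$$

The integrand is positive unless $g=J$. At $x=\partial$ this forces $J=1$ a.s., and then $g=1$ $\nu$-a.e. ∎

## 9. The limit at the critical parameter

**Proposition 9.1.** *Every sequence $\beta_j\uparrow\gamma$ with $\beta_j<\gamma$ has a subsequence along which $M_{\beta_j}$ converges weakly, a.s., to a balanced $\gamma$-chaos.*

The proof has five steps. The first shows that a logarithmic singularity of strength $a<\gamma$ creates little mass near its pole, uniformly in $\beta$. The second compares strengths $a$ and $\beta$. The third combines the two to show that $M_\beta$ does not concentrate. The fourth deduces compactness in probability, and the fifth identifies the limit.

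Write $M=M_\beta$, $Z=M(D)$ and $Z_{x,a}=M_{x,a}(D)$. For $x\in K$, let $B_k=B(x,e^{-k})$, where $k\ge k_0$ and $e^{-k_0}<\frac12\operatorname{dist}(K,\partial D)$. Let $\sigma_k$ be the uniform probability on $\partial B_k$, and put

$$v_k=\operatorname{Var}X(\sigma_k)=k+O(1),\qquad L_k^a=e^{aX(\sigma_k)-a^2v_k/2}.$$

Outside $B_k$ we have $G\sigma_k=G(x,\cdot)$. So by (4.1), if $\Psi\ge0$ depends only on the restriction of a measure to $D\setminus B_k$,

$$\mathbb E\,\Psi(M_{x,a})=\mathbb E\big[L_k^a\,\Psi(M)\big].\tag{9.1}$$

For $t>0$ define

$$\Lambda_k(a)=\mathbb E\,e^{-tM_{x,a}(D\setminus B_k)},\qquad\Lambda_\infty(a)=\lim_k\Lambda_k(a)=\mathbb E\,e^{-tZ_{x,a}} .$$

By (2.2), $\mathbb E(1+Z)^{-1}=1-\nu(D)>0$. Hence for each $T$ there is $c_0>0$, independent of $\beta$, such that

$$\Lambda_\infty(0)=\mathbb E\,e^{-tZ}\ge c_0\qquad(t\le T).\tag{9.2}$$

### Step 1: Singularities of strength less than $\gamma$

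**Lemma 9.2.** *Fix $0<a_*<b<\gamma$ and $l,T\ge1$. There are $c,C,\kappa>0$ such that*

$$\Lambda_k(a)-\Lambda_\infty(a)\le Ce^{-\kappa k},\qquad\Lambda_\infty(a)\ge c$$

*for all $\beta<\gamma$, $x\in K_{b,l}$, $a\in[0,a_*]$, $t\le T$ and $k\ge k_0$.*

*Proof.* Let $I_k=e^{-tM(D\setminus B_k)}-e^{-tM(D\setminus B_{k+1})}\in[0,1]$. For $y,z\ge0$,

$$e^{-ty}\min(1,tz)\le(1+t)\,\frac{z}{1+y+z}.$$

Take $y=M(D\setminus B_k)$ and $z=M(B_k)$. Then (2.2) gives

$$\mathbb EI_k\le(1+T)\,\nu(B_k)\le Ce^{-b^2k/2}.$$

By (9.1) and Hölder's inequality with exponent $p=b/a_*$,

$$\Lambda_k(a)-\Lambda_{k+1}(a)=\mathbb E[L_{k+1}^aI_k]\le e^{(p-1)a_*^2v_{k+1}/2}(\mathbb EI_k)^{1-1/p}\le Ce^{-\kappa k},$$

where $\kappa=(b-a_*)^2/2$. Summing over $k$ proves the first bound.

Now let $0\le a'<a\le a_*$ with $(a-a')^2\le\kappa/2$. By (9.1) and the Cauchy–Schwarz inequality,

$$\Lambda_\infty(a')^2\le\Lambda_k(a')^2\le\Lambda_k(a)\,\mathbb E\big[(L_k^{a'})^2/L_k^a\big]=\Lambda_k(a)\,e^{(a-a')^2v_k}.$$

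Combined with the first bound, this gives

$$\Lambda_\infty(a)\ge c'\Lambda_\infty(a')^2e^{-\kappa k/2}-Ce^{-\kappa k}\qquad(k\ge k_0).$$

By choosing $k$ large, a uniform positive lower bound at $a'$ yields one at $a$. Starting from (9.2), a fixed number of such steps covers $[0,a_*]$. ∎

### Step 2: Changing the strength of the singularity

For $\nu$-a.e. $x$ and all $a\le\beta$, we have $Z_{x,a}\le Z_{x,\beta}<\infty$ a.s. For these $x$ and $a$, define a measure by

$$\rho_a(W)=\frac{\mathbb E\big[tM_{x,a}(W)e^{-tZ_{x,a}}\big]}{\mathbb E\,e^{-tZ_{x,a}}}.$$

**Lemma 9.3.** *There is a constant $C_K$, depending only on $K$ and $D$, such that for $0\le a\le\beta$, $t>0$ and Borel sets $W$,*

$$\rho_\beta(W)\le\rho_a(W)+C_K\,(\beta-a)/\beta .$$

*Proof.* Let $\mathbb E_a$ denote expectation under the measure $\mathbb P_{a\sigma_k,\,t\mathbf 1_{K\setminus B_k}}$ of Section 6, for the $\beta$-chaos $M$. The density of the measure for $\beta$ with respect to the measure for $a$ is proportional to the increasing variable $e^{(\beta-a)X(\sigma_k)}$.

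Fix a nonzero test function $f\ge0$, and let $h=Gf$. By Proposition 6.1, $\mathbb E_\beta X(f)\ge\mathbb E_aX(f)$, and

$$\Delta(W)=t\,\mathbb E_\beta M(W\setminus B_k)-t\,\mathbb E_aM(W\setminus B_k)$$

is a positive measure on $K$. By (6.2),

$$\beta\int h\,d\Delta=(\beta-a)\,\sigma_k(h)-\big(\mathbb E_\beta X(f)-\mathbb E_aX(f)\big)\le(\beta-a)\|h\|_\infty .$$

Thus $\Delta(W)\le C_K(\beta-a)/\beta$, with $C_K=\|h\|_\infty/\min_Kh$. By (9.1) and bounded convergence, $t\,\mathbb E_aM(W\setminus B_k)\to\rho_a(W)$ as $k\to\infty$, and likewise for $\beta$. ∎

### Step 3: Absence of concentration

Put

$$q_\beta(r)=\mathbb E\Big[(1+Z)^{-2}\int M(B(x,r))\,M(dx)\Big].$$

**Lemma 9.4.** $\displaystyle\lim_{r\downarrow0}\limsup_{\beta\uparrow\gamma}q_\beta(r)=0$.

*Proof.* Use $(1+Z)^{-2}=\int_0^\infty te^{-t(1+Z)}dt$. For $T\ge1$, the range $t>T$ contributes at most $e^{-T}$, because $(tZ)^2e^{-tZ}\le1$. By Lemma 8.1, the remaining range contributes

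$$\int\nu(dx)\int_0^T\rho_\beta(B_k)\,\pi_x(dt),\qquad\pi_x(dt)=g(x)\,e^{-t}\,\mathbb E\big[e^{-tZ_{x,\beta}}\big]\,dt,$$

to $q_\beta(e^{-k})$. By (8.1), $\pi_x$ is a probability measure on $(0,\infty)$.

Let $t\le T$. Lemma 9.3 with $a=0$ and (9.2) give $\rho_\beta(B_k)\le C_K+1/c_0$ for $\nu$-a.e. $x$.

Now fix $0<a<b<\gamma$, and let $\beta\ge a$ and $x\in K_{b,l}$. Since $ue^{-u}\le1-e^{-u}$, Lemma 9.2 gives

$$\rho_a(B_k)\le\frac{\Lambda_k(a)-\Lambda_\infty(a)}{\Lambda_\infty(a)}\le Ce^{-\kappa k}.$$

Using Lemma 9.3 once more, we obtain for all $\beta\in[a,\gamma)$

$$q_\beta(e^{-k})\le e^{-T}+(C_K+1/c_0)\,\nu(K\setminus K_{b,l})+C_K\frac{\gamma-a}{a}+Ce^{-\kappa k}.$$

Let $k\to\infty$, then $l\to\infty$, then $a\uparrow\gamma$, and finally $T\to\infty$. ∎

### Step 4: Compactness in probability

Let $\theta(z)=1/(1+z)$.

**Lemma 9.5.** *If $\psi$ is continuous and strictly positive on $K$, then the sequence $\theta(M_{\beta_j}(\psi))$ is relatively compact in $L^1(\mathbb P)$.*

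*Proof.* Let $\varepsilon>0$. By Lemma 9.4, choose $\delta$ so small that $q_{\beta_j}(2\delta)\le\varepsilon^2$ for all large $j$ and that squares of side $\delta$ meeting $K$ have their closures in $D$. Choose a grid of mesh $\delta$ whose lines are $\nu$-null. Let $U$ be the union of the open squares $S$ of this grid that meet $K$, and write $Y=Y_U$.

By Lemma 4.1(c), $M(\psi)$ is the sum of the variables $M(\psi\mathbf 1_S)$, which are independent given $Y$. Deleting one summand changes $\theta(M(\psi))$ by at most

$$\frac{M(\psi\mathbf 1_S)}{1+M(\psi)}\le C_\psi\,\frac{M(S)}{1+Z}.$$

The Efron–Stein inequality [10, Theorem 3.1] bounds the variance of a function of independent variables by the sum of the mean squared changes caused by deleting each variable. Applied conditionally on $Y$, it gives

$$\big\|\theta(M(\psi))-\mathbb E[\theta(M(\psi))\mid Y]\big\|_2^2\le C_\psi^2\,q_\beta(2\delta).$$

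Choose a compact set $K'\subset K\cap U$ with $\nu(K\setminus K')\le\varepsilon$. By (2.2),

$$\big\|\theta(M(\psi))-\theta(M(\psi\mathbf 1_{K'}))\big\|_1\le C_\psi\,\varepsilon .$$

Therefore, for large $j$, the variable $\theta(M_{\beta_j}(\psi))$ is within $2C_\psi\varepsilon$ in $L^1$ of $\Theta_j(Y|_{K'})$, where

$$\Theta_j(y)=\mathbb E\,\theta\Big(\sum_S\int_{K'\cap S}\psi\,e^{\beta_jy}\,dM_{\beta_j}^S\Big),\qquad y\in C(K').$$

The functions $\Theta_j$ take values in $[0,1]$ and are $\gamma$-Lipschitz on the separable space $C(K')$. Every subsequence therefore has a pointwise convergent subsequence. By bounded convergence, the variables $\Theta_j(Y|_{K'})$ are relatively compact in $L^1$. Since $\varepsilon$ was arbitrary, the original sequence is totally bounded. ∎

### Step 5: Identification of the limit

Take a countable dense set of strictly positive functions $\psi\in C(K)$, containing the constant $1$. By Lemma 9.5 there is a subsequence along which every $M_{\beta_j}(\psi)$ converges a.s. in $[0,\infty]$.

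Let $Z_\infty=\lim_jM_{\beta_j}(D)$. The event $\{Z_\infty<\infty\}$ is invariant under smooth shifts, and $\mathbb E\,\theta(Z_\infty)=1-\nu(D)>0$. By Lemma 4.1(b), $Z_\infty<\infty$ a.s. Hence $M_{\beta_j}$ converges weakly, a.s., to a finite measure $M_\gamma$ that is a function of $X$.

For a test function $h$, the laws of $X$ and $X+h$ are equivalent, so the convergence also holds at $X+h$. Thus

$$M_\gamma^{X+h}=\lim_je^{\beta_jh}M_{\beta_j}^X=e^{\gamma h}M_\gamma^X\quad\text{a.s.}$$

Finally, (2.2), tested against continuous functions, passes to the limit by bounded convergence. This proves Proposition 9.1. ∎

## 10. The proofs of Theorems 2.1 and 2.3

*Proof of Theorem 2.3.* Existence is given by Lemma 8.2 for $\beta<\gamma$ and by Proposition 9.1 for $\beta=\gamma$. Uniqueness is Lemma 8.3. In particular, all the subsequential limits in Proposition 9.1 coincide, which gives convergence in probability. ∎

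*Proof of Theorem 2.1.* Necessity is Proposition 5.1. Conversely, assume (A1). Choose disjoint compact sets $K_i\subset D$ whose union has full $\nu$-measure. A positive multiple of $\nu|_{K_i}$ satisfies (A1) and (A2), so Theorem 2.3 provides a finite $\gamma$-chaos $M^{(i)}$ based on $\nu|_{K_i}$. By the Borel–Cantelli lemma there are constants $c_i>0$ with $\sum_ic_iM^{(i)}(D)<\infty$ a.s. Then $\sum_ic_iM^{(i)}$ is a $\gamma$-chaos based on $\nu$. ∎

*Proof of Corollaries 2.4 and 3.2.* For a chaos carried by a compact set, the left side of (2.2) satisfies (A2), and it satisfies (A1) by Proposition 5.1. Theorem 2.3 shows that the resulting map is bijective.

For Corollary 3.2, write $M=g_0(M+M')$ by Theorem 2.2. The set $\{g_0=1\}$ is a.s. $M'$-null, hence Lebesgue null, hence a.s. $M$-null. Thus $M=g_0(1-g_0)^{-1}M'$. If $\gamma>2$, apply Proposition 5.1 with $A=D$. ∎

## 11. Other fields

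Equation (1.1) involves the law of $X$ only through its null sets. Theorems 2.1 and 2.2 therefore hold for every random distribution whose law is equivalent to that of $X$.

By Lemma 4.1(b), a chaos carried by a compact set $K$ depends only on the component of $X$ orthogonal to $H_0^1(D\setminus K)$, that is, on the trace of $X$ on $K$. Taking $K$ to be a segment or a circle, the results cover the one-dimensional log-correlated fields obtained in this way. The largest admissible parameter is then $\sqrt2$.

We make no claim for log-correlated fields in dimension three or more. Proposition 6.1 rests on the inequality $(e_i,e_j)_\nabla\le0$, which holds because the Cameron–Martin norm is a Dirichlet form. That property fails in those dimensions, and Proposition 7.1 and Lemma 9.3 would need different proofs.

## References

[1] Albeverio, S. and Høegh-Krohn, R. (1974). The Wightman axioms and the mass gap for strong interactions of exponential type in two-dimensional space-time. *J. Funct. Anal.* **16** 39–82.

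[2] Aldous, D. J. and Bandyopadhyay, A. (2005). A survey of max-type recursive distributional equations. *Ann. Appl. Probab.* **15** 1047–1110.

[3] Alsmeyer, G., Biggins, J. D. and Meiners, M. (2012). The functional equation of the smoothing transform. *Ann. Probab.* **40** 2069–2105.

[4] Aru, J., Powell, E. and Sepúlveda, A. (2019). Critical Liouville measure as a limit of subcritical measures. *Electron. Commun. Probab.* **24**, no. 18.

[5] Berestycki, N. (2017). An elementary approach to Gaussian multiplicative chaos. *Electron. Commun. Probab.* **22**, no. 27.

[6] Berestycki, N. and Powell, E. Gaussian free field and Liouville quantum gravity. arXiv:2404.16642.

[7] Bhatia, M., Gwynne, E. and Sung, J. Area measures and branched polymers in supercritical Liouville quantum gravity. arXiv:2410.12693.

[8] Biggins, J. D. and Kyprianou, A. E. (2005). Fixed points of the smoothing transform: the boundary case. *Electron. J. Probab.* **10** 609–631.

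[9] Biskup, M. and Louidor, O. (2020). Conformal symmetries in the extremal process of two-dimensional discrete Gaussian free field. *Comm. Math. Phys.* **375** 175–235.

[10] Boucheron, S., Lugosi, G. and Massart, P. (2013). *Concentration Inequalities.* Oxford Univ. Press.

[11] Duplantier, B., Rhodes, R., Sheffield, S. and Vargas, V. (2014). Critical Gaussian multiplicative chaos: convergence of the derivative martingale. *Ann. Probab.* **42** 1769–1808.

[12] Duplantier, B., Rhodes, R., Sheffield, S. and Vargas, V. (2014). Renormalization of critical Gaussian multiplicative chaos and KPZ relation. *Comm. Math. Phys.* **330** 283–330.

[13] Durrett, R. and Liggett, T. M. (1983). Fixed points of the smoothing transformation. *Z. Wahrsch. Verw. Gebiete* **64** 275–301.

[14] Falconer, K. (1997). *Techniques in Fractal Geometry.* Wiley.

[15] Fortet, R. (1940). Résolution d'un système d'équations de M. Schrödinger. *J. Math. Pures Appl.* **19** 83–105.

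[16] Guerra, F., Rosen, L. and Simon, B. (1975). The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics. *Ann. of Math.* **101** 111–259.

[17] Junnila, J. and Saksman, E. (2017). Uniqueness of critical Gaussian chaos. *Electron. J. Probab.* **22**, no. 11.

[18] Kahane, J.-P. (1985). Sur le chaos multiplicatif. *Ann. Sci. Math. Québec* **9** 105–150.

[19] Karlin, S. and Rinott, Y. (1980). Classes of orderings of measures and related correlation inequalities. I. *J. Multivariate Anal.* **10** 467–498.

[20] Lacoin, H. Critical Gaussian multiplicative chaos for singular measures. arXiv:2304.05781.

[21] Lebowitz, J. L. and Martin-Löf, A. (1972). On the uniqueness of the equilibrium state for Ising spin systems. *Comm. Math. Phys.* **25** 276–282.

[22] Pitt, L. D. (1982). Positively correlated normal variables are associated. *Ann. Probab.* **10** 496–499.

[23] Powell, E. (2021). Critical Gaussian multiplicative chaos: a review. *Markov Process. Related Fields* **27** 557–606.

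[24] Shamov, A. (2016). On Gaussian multiplicative chaos. *J. Funct. Anal.* **270** 3224–3261.
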